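\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{remarks}[lemma]{Remarks}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\et}{\mathrm{\acute et}}

\begin{document}

\title[The generic fiber of a torsor]{The generic fiber of a torsor under a non-constant group scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14L15, 20G35; Secondary 13F05}
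\keywords{Torsors, reductive group schemes, Grothendieck--Serre conjecture, Pr\"ufer domains, versal torsors}

\begin{abstract}
Let $R$ be a semilocal domain which is ind-smooth over a Pr\"ufer domain. We prove the Grothendieck--Serre conjecture for every reductive $R$-group scheme. When $R$ is geometrically regular over a field $k$, possibly imperfect, we also prove that \'etale torsors under an arbitrary algebraic $k$-group, or under a twist of one, are determined by their generic fibers. Both theorems rest on the fact that a twisted group scheme becomes constant over a Nagata extension of $R$.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a semilocal domain with field of fractions $K$ and let $G$ be an $R$-group scheme. Passage to the generic fiber defines a map of pointed sets
\begin{equation}\label{res}
H^{1}(R_{\et},G)\to H^{1}(K_{\et},G).
\end{equation}
The {\it Grothendieck--Serre conjecture} asserts that \eqref{res} is injective if $R$ is regular and $G$ is reductive. It is a nonabelian counterpart of the comparisons between a regular base and its generic points that enter into Gonz\'alez-Avil\'es' computation of the units-Picard complex of a reductive group scheme \cite[\S4]{ga}.

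If $R$ is an algebra over a ring $\OO$, we call $G$ {\it constant} if it is obtained by base change from $\OO$. The constant and non-constant cases of the conjecture have had separate histories. When $\OO$ is an infinite field, the kernel of \eqref{res} was shown to be trivial for constant groups by Colliot-Th\'el\`ene and Ojanguren \cite{cto} and Raghunathan \cite{rag}. Non-constant groups were treated twenty years later by Fedorov and Panin \cite{fp}, and Panin \cite{pan} removed the restriction on the field. When $R$ is geometrically regular over a Dedekind domain $\OO$, the constant case is due to Guo and Liu \cite{gl1}. The non-constant case was obtained for quasi-split groups by \v{C}esnavi\v{c}ius \cite{ces}, for totally isotropic groups by \v{C}esnavi\v{c}ius and Fedorov \cite{cf} and, very recently, for all groups by Liu \cite{liu}.

In this paper we show that the non-constant case can be deduced from the constant one. We apply this to two theorems on constant groups which, as far as we know, have had no general non-constant version.

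The first is the theorem of Guo and Liu, in which $\OO$ may be any semilocal Pr\"ufer domain, for example a valuation ring of arbitrary rank. For non-constant $G$ and non-noetherian $\OO$, the conjecture was known when $R$ is itself a Pr\"ufer domain \cite[Appendix A]{gl1} and when $G$ is quasi-split and $\OO$ has dimension one \cite[Theorem 8.1]{gl2}. We prove it in general:

\begin{theorem}\label{1.1} {\rm (=Theorem \ref{main1})} Let $R$ be a semilocal domain which is ind-smooth over a Pr\"ufer domain and let $G$ be a reductive $R$-group scheme. Then the map \eqref{res} is injective.
\end{theorem}

Theorem \ref{1.1} contains the main theorems of \cite{fp, pan, liu}. It also has a consequence over an arbitrary integral noetherian base $S$, however singular or ramified: a generically trivial torsor under a reductive group scheme on a smooth $S$-scheme becomes Zariski locally trivial after a modification of $S$ (Corollary \ref{modif}).

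The second is the theorem of Bouthier, \v{C}esnavi\v{c}ius and Scavia \cite{bcs}, according to which \eqref{res} has trivial kernel if $R$ is geometrically regular over a field $k$ and $G$ is any smooth $k$-group. This is weaker than injectivity. Indeed, the fiber of \eqref{res} through the class of a torsor $E$ is the kernel of the analogous map for the twist of $G$ by $E$, and this twist is not constant. Nor does injectivity follow from \cite{fp} by d\'evissage when $k$ is imperfect, since pseudo-reductive and wound unipotent groups then intervene. We prove:

\begin{theorem}\label{1.2} {\rm (=Theorem \ref{main2})} Let $k$ be a field, let $R$ be a noetherian semilocal domain which is geometrically regular over $k$ and let $G$ be a $k$-group scheme of finite type. Then the map \eqref{res} is injective. The same holds for the twist of $G$ by any \'etale torsor over $R$ under a $k$-group scheme of finite type that acts on $G$ by group automorphisms.
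\end{theorem}

The main ingredient of both proofs is Proposition \ref{const}, which is elementary. Suppose, for simplicity, that $\OO=k$ is a field and that $G$ is the twist of a $k$-group by a torsor $P$ under a smooth subgroup $H$ of $\GL_{n}$. Then $P$ is the pullback of $\GL_{n}\to\GL_{n}/H$ along a point $b\in(\GL_{n}/H)(R)$. Translating $b$ by a generic matrix $T$ does not change $P$, but it sends the {\it whole} of $\spec R(T)$, closed points included, to the generic point of $\GL_{n}/H$. Thus, over the Nagata extension $R(T)$, the group $G$ is constant relative to the function field of $\GL_{n}/H$. It then remains to specialize $T$. The versal torsor $\GL_{n}\to \GL_{n}/H$ is, of course, classical \cite[Part I, \S5]{gms}, but we have not found this use of it in the literature. It takes the place of the technique of equating group schemes on a relative curve, which goes back to \cite{op}. The specialization step over finite residue fields (Proposition \ref{desc}) follows arguments of Panin \cite{pan} and \v{C}esnavi\v{c}ius \cite{ces}.

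We do not prove the Grothendieck--Serre conjecture for all ramified regular local rings (for quasi-split groups in dimension two, see \cite{guo}). For such rings we obtain only a tame case (Corollary \ref{tame}) and a reduction to constant groups (Remark \ref{rems}(b)).

\section{Preliminaries}

\subsection{Generalities}\label{gen}

A {\it semilocal} ring is a nonzero commutative ring with finitely many maximal ideals. It need not be noetherian. The residue field of a prime ideal $\p$ is denoted by $k(\p)$. An {\it algebraic group} over a field is a group scheme of finite type. Reductive group schemes have connected fibers.

A {\it Pr\"ufer domain} is a domain whose local rings are valuation rings. Fields and Dedekind domains are examples. An algebra over a ring $\OO$ is {\it ind-smooth} if it is a filtered colimit of smooth $\OO$-algebras. This property is preserved by localization. By Popescu's theorem \cite[Tag 07GC]{sp}, a flat homomorphism of noetherian rings with geometrically regular fibers is ind-smooth. A smooth algebra over a Pr\"ufer domain is a finite product of normal domains, whence a domain which is ind-smooth over a Pr\"ufer domain is normal.

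Let $R$ be a semilocal ring and let $T=(T_{1},\dots,T_{N})$ be a set of indeterminates. A polynomial in $R[T]$ is {\it primitive} if its coefficients generate the unit ideal. The {\it Nagata extension} $R(T)$ is obtained from $R[T]$ by inverting all primitive polynomials. Equivalently, it is the semilocal ring of $\A^{N}_{R}$ at the generic points of the closed fibers. Its residue fields are the infinite fields $k(\m)(T)$, where $\m$ ranges over the maximal ideals of $R$, and
\[
R(T_{1},\dots,T_{N})=R(T_{1})(T_{2},\dots,T_{N}).
\]
If $R$ is a domain (respectively, a valuation ring, a regular local ring), then so is $R(T)$.

\subsection{Torsors}\label{tors}

All torsors are right torsors for the \'etale topology. For smooth group schemes these are the same as fppf torsors. A torsor over a domain is {\it generically trivial} if it has a point over the field of fractions.

If a sheaf of groups $M$ acts on a sheaf of groups $G$ by automorphisms and $P$ is an $M$-torsor, we write $G^{P}=P\wedge^{M}G$ for the {\it twist} of $G$ by $P$. In particular, a $G$-torsor $E$ defines a twist $G^{E}$ via conjugation. There is a bijection
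\[
H^{1}(R_{\et},G)\simeq H^{1}(R_{\et},G^{E}),
\]
compatible with localization, which sends the class of $E$ to the base point \cite[III, 2.6]{gi}. Therefore \eqref{res} is injective if, and only if, every generically trivial $G^{E}$-torsor is trivial for every $E$.

We will also use the fact that a twist of a twist is again a twist. Namely, if $P$ is given by a cocycle $(m_{ij})$ and a $G^{P}$-torsor $E$ is given by a twisted cocycle $(g_{ij})$, then $(g_{ij}m_{ij})$ is a cocycle with values in $G\rtimes M$. It defines a $(G\rtimes M)$-torsor $Q$ such that
\begin{equation}\label{twtw}
(G^{P})^{E}\simeq G^{Q},
\end{equation}
where $G\rtimes M$ acts on its normal subgroup $G$ by conjugation.

\begin{lemma}\label{isot} Let $R$ be a normal domain and let $G$ be a reductive $R$-group scheme. Then there exist a reductive $\Z$-group scheme $G_{0}$, a smooth closed subgroup scheme $H$ of some $\GL_{n,\Z}$ which acts on $G_{0}$ by automorphisms, and an $H$-torsor $P$ over $R$ such that $G\simeq G_{0}^{P}$ and $\GL_{n,\Z}/H$ is an affine scheme.
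\end{lemma}
\begin{proof} Since $R$ is the filtered union of its normal subrings of finite type over $\Z$, we may assume that $R$ is noetherian. The group $G$ is an \'etale form of a split reductive $\Z$-group scheme $G_{0}$, and
\[
\mathrm{Aut}(G_{0})=G_{0}^{\rm ad}\rtimes\Theta
\]
with $\Theta$ a constant discrete group \cite[XXIV, 1.3]{sga3}. Since $R$ is normal, the connected components of the $\Theta$-torsor $\mathrm{Isom}(G_{0},G)/G_{0}^{\rm ad}$ are finite over $R$ \cite[X, 5.14]{sga3}. Any one of them is a torsor under a finite subgroup $\Gamma$ of $\Theta$. Its inverse image $P$ in $\mathrm{Isom}(G_{0},G)$ is a torsor under $H=G_{0}^{\rm ad}\rtimes\Gamma$, and $G\simeq G_{0}^{P}$.

The smooth affine $\Z$-group scheme $H$ is a closed subgroup scheme of some $\GL_{n,\Z}$ \cite[1.4.5]{bt}. Its identity component is reductive and its group of components is finite. Hence it is geometrically reductive and $\GL_{n,\Z}/H$ is affine \cite[Theorems 9.7.6 and 9.4.1]{al}.
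\end{proof}

\subsection{Three known theorems}

Our proofs use the following results. Note that in the first two the group is constant.

\begin{theorem}[Guo--Liu \cite{gl1}]\label{GL} Let $\OO$ be a semilocal Pr\"ufer domain, $G$ a reductive $\OO$-group scheme and $R$ a semilocal domain which is ind-smooth over $\OO$. Then every generically trivial $G$-torsor over $R$ is trivial.
\end{theorem}

\begin{theorem}[Bouthier--\v{C}esnavi\v{c}ius--Scavia \cite{bcs}]\label{BCS} Let $F$ be a field, $G$ a smooth algebraic $F$-group and $R$ a semilocal domain which is ind-smooth over $F$. Then every generically trivial $G$-torsor over $R$ is trivial.
\end{theorem}

Both statements reduce at once to the case where $R$ is a semilocal ring of an integral smooth affine scheme. In effect, write $R=\varinjlim A_{i}$ with each $A_{i}$ smooth over the base. A torsor over $R$ that is trivial over $R[1/f]$, where $f\neq0$, descends to a torsor over some $A_{i}$ that is trivial over $A_{i}[1/f_{i}]$, where $f_{i}$ maps to $f$. We may replace $A_{i}$ by the factor that maps nontrivially to $R$, and then localize at the inverse images of the maximal ideals of $R$.

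The third result is due to Panin and Stavrova. We quote it in the generality of \cite[Theorem 3.5]{cf}.

\begin{theorem}\label{P1} Let $R$ be a semilocal ring and let $G$ be a reductive $R$-group scheme. Then the restrictions of a $G$-torsor over $\PP^{1}_{R}$ to the sections $0$ and $\infty$ are isomorphic.
\end{theorem}

\section{The Nagata extension of a torsor}

\subsection{A constancy statement}

Let $\OO$ be a Pr\"ufer domain and let $H$ be a smooth closed subgroup scheme of $\GL_{n,\OO}$. We assume that the quotient
\[
B=\GL_{n,\OO}/H
\]
is a quasi-projective $\OO$-scheme. This is automatic if $\OO$ is a field, and it holds for the groups of Lemma \ref{isot}. The projection $\pi\colon\GL_{n,\OO}\to B$ is an $H$-torsor. Consequently, $B$ is integral and smooth over $\OO$, with irreducible fibers. We write $T=(T_{ij})$ for the $n^{2}$ coordinates on $\GL_{n}$.

\begin{proposition}\label{const} Let $R$ be a semilocal $\OO$-algebra and let $P$ be an $H$-torsor over $R$. Then there exist a semilocal ring $\OO'$ of $B$, an $H$-torsor $P'$ over $\OO'$ and a homomorphism of $\OO$-algebras $\OO'\to R(T)$ such that
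\begin{enumerate}
\item[(i)] $P\times_{R}R(T)\simeq P'\times_{\OO'}R(T)$,
\item[(ii)] $\OO'$ is a semilocal Pr\"ufer domain, and is a field if $\OO$ is a field, and
\item[(iii)] if $R$ is ind-smooth over $\OO$, then $R(T)$ is ind-smooth over $\OO'$.
\end{enumerate}
\end{proposition}
\begin{proof} Since $R$ is semilocal, the $\GL_{n}$-torsor $P\wedge^{H}\GL_{n}$ is trivial. Thus there is an $H$-equivariant morphism $\iota\colon P\to\GL_{n,\OO}$. It induces a point $b\in B(R)$ such that $P$ is the pullback of $\pi$ along $b$. Define
\[
\mu\colon\GL_{n,R}\to B,\qquad g\mapsto g\cdot b.
\]
Left translations commute with the right action of $H$ on $\GL_{n}$. Hence the following square, whose top arrow is a morphism of $H$-torsors lying over $\mu$, is cartesian:
\begin{equation}\label{sq}
\xymatrix{
\GL_{n,\OO}\times_{\OO}P\ar[d]\ar[rrr]^(.55){(g,\,y)\,\mapsto\, g\,\iota(y)}&&&\GL_{n,\OO}\ar[d]^{\pi}\\
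\GL_{n,R}\ar[rrr]^(.55){\mu}&&&B.
}
\end{equation}

Let $\m$ be a maximal ideal of $R$ and let $\p$ be its inverse image in $\OO$. Write $\xi_{\m}$ for the generic point of $\GL_{n,k(\m)}$ and $\eta_{\p}$ for the generic point of $B_{k(\p)}$. The restriction of $\mu$ to the fiber over $\m$ is the composition
\[
\GL_{n,k(\m)}\to B_{k(\m)}\to B_{k(\p)}.
\]
The first arrow is an orbit map of a transitive action, so both arrows are surjective. We conclude that
\begin{equation}\label{key}
\mu(\xi_{\m})=\eta_{\p}.
\end{equation}

Since $\det(T_{ij})$ is primitive, $R(T)$ is the semilocal ring of $\GL_{n,R}$ at the points $\xi_{\m}$. The finitely many points $\eta_{\p}$ lie in an affine open subscheme of $B$. Let $\OO'$ be the semilocal ring of $B$ at these points and let $P'$ be the restriction of $\pi$ to $\OO'$. By \eqref{key}, $\mu$ induces a homomorphism $\OO'\to R(T)$. Now (i) follows from \eqref{sq}.

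To prove (ii), note that $\pi$ maps the generic point of $\GL_{n,k(\p)}$ to $\eta_{\p}$. Thus it induces a flat local homomorphism
\[
\OO_{B,\eta_{\p}}\to\OO_{\p}(T).
\]
The target is a valuation ring, and divisibility descends along faithfully flat homomorphisms. Therefore the domain $\OO_{B,\eta_{\p}}$ is a valuation ring, which shows that $\OO'$ is a Pr\"ufer domain. If $\OO$ is a field, then $\OO'$ is the function field of $B$.

To prove (iii), write $R=\varinjlim A_{i}$ with each $A_{i}$ smooth over $\OO$. We may assume that $b$ comes from compatible points $b_{i}\in B(A_{i})$. These define $H$-torsors $P_{i}$ over $A_{i}$, morphisms $\iota_{i}\colon P_{i}\to\GL_{n,\OO}$ and $\mu_{i}\colon\GL_{n,A_{i}}\to B$, and cartesian squares like \eqref{sq}. The top arrow of such a square is the composition of the automorphism $(g,y)\mapsto(g\,\iota_{i}(y),y)$ of $\GL_{n,\OO}\times_{\OO}P_{i}$ and the first projection. It is smooth, since $P_{i}$ is smooth over $\OO$. By descent along $\pi$, the morphism $\mu_{i}$ is smooth as well.

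Since $B$ is separated, the schemes $\GL_{n,A_{i}}\times_{B}\spec\OO'$ are affine, and they are smooth over $\OO'$. Their limit is $\GL_{n,R}\times_{B}\spec\OO'$, and $R(T)$ is a localization of the coordinate ring of this limit. This proves (iii).
\end{proof}

\subsection{Specialization}

We now pass back from $R(T)$ to $R$, where $T=(T_{1},\dots,T_{N})$.

\begin{lemma}\label{spec} Let $R$ be a semilocal ring and let $E$ be an algebraic space of finite presentation over $R$ such that $E(R(T))\neq\emptyset$.
\begin{enumerate}
\item[(i)] If the residue fields of $R$ at its maximal ideals are infinite, then $E(R)\neq\emptyset$.
\item[(ii)] For every sufficiently large integer $\ell$, there exists a finite \'etale $R$-algebra $R_{\ell}$ of degree $\ell$ such that $E(R_{\ell})\neq\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof} There is a primitive polynomial $f$ such that $E$ has a point over $R[T][1/f]$. Let $R'$ be a semilocal $R$-algebra whose residue fields at maximal ideals have more than $\deg f$ elements. Then $f$ takes a nonzero value over each of these fields. By the Chinese remainder theorem, $f(a)$ is a unit for some $a\in(R')^{N}$, whence $E(R')\neq\emptyset$. This proves (i).

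For (ii), take $R_{\ell}=R[y]/(q)$, where $q$ is monic of degree $\ell$ and separable modulo every maximal ideal $\m$, and is irreducible modulo $\m$ whenever $k(\m)$ is finite. The residue fields of $R_{\ell}$ at its maximal ideals have at least $2^{\ell}$ elements.
\end{proof}

For torsors under reductive group schemes, no hypothesis on the residue fields is needed. The next statement is a special case of known theorems on relative curves (cf.\ \cite[Theorem 5.1]{gl1}). We include a proof for completeness.

\begin{proposition}\label{desc} Let $R$ be a semilocal ring and let $G$ be a reductive $R$-group scheme. If a $G$-torsor $E$ over $R$ becomes trivial over $R(T)$, then $E$ is trivial.
\end{proposition}
\begin{proof} By Lemma \ref{spec}(i) applied to $R(T_{1})$, we may assume that $N=1$. Then $E$ is trivial over $R[T][1/f]$ for some primitive $f$. Let $Z\subset\PP^{1}_{R}$ be the sum of the sections $0$ and $\infty$ and the divisor of the homogenization of $f$. Then $Z$ is finite and locally free over $R$, and $E$ is trivial over $\PP^{1}_{R}\setminus Z$. If $Z$ were disjoint from $\infty$, we could glue directly. We will therefore embed an \'etale cover of $Z$ in $\A^{1}_{R}$.

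Let $D$ be the semilocal ring of $\PP^{1}_{R}$ at the closed points of $Z$ and let $\ell$ be a large integer. By the Chinese remainder theorem, there exists a monic polynomial $q\in D[y]$ of degree $\ell$ whose constant term vanishes on the section $0$ and which has the following properties at every closed point $z$ of $Z$, where $\m$ denotes the maximal ideal of $R$ below $z$:
\begin{enumerate}
\item[(a)] if $k(\m)$ is infinite, then $q$ splits over $k(z)$ into distinct linear factors;
\item[(b)] if $k(\m)$ is finite, then $q$ is irreducible over $k(z)$, except when $z$ lies on the section $0$, where $q$ is the product of $y$ and an irreducible polynomial.
\end{enumerate}
Then $D'=D[y]/(q)$ is finite and \'etale over $D$, and the section $0$ lifts to a section $s\colon\spec R\to\spec D'$ given by $y=0$. Let $Z'$ be the inverse image of $Z$ in $\spec D'$. Write $W_{\m}$ for the closed fiber over $\m$ of the subscheme defined by the square of the ideal of $Z'$.

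We claim that $W_{\m}$ admits a closed immersion into $\A^{1}_{k(\m)}$ which sends $s(\m)$ to the origin. In case (a), $W_{\m}$ is a disjoint union of $\ell$ copies of a finite subscheme of $\PP^{1}_{k(\m)}$. Since $k(\m)$ is infinite, automorphisms of $\PP^{1}_{k(\m)}$ move these copies to disjoint subschemes of $\A^{1}_{k(\m)}$, as required. In case (b), $W_{\m}$ is a disjoint union of schemes of the form $\spec k(z')[\epsilon]/(\epsilon^{e})$, and their number does not depend on $\ell$. The point $s(\m)$ has degree $1$ and all other points have degree at least $\ell-1$. If $\ell$ is large, then $\A^{1}_{k(\m)}$ has enough closed points of each of these degrees, and the claim follows.

The section $s$ meets $W_{\m}$ in the reduced point $s(\m)$. Hence there is an element $\tau\in D'$ which vanishes on $s$ and induces the chosen immersion on every $W_{\m}$. Since $W_{\m}$ contains the first infinitesimal neighborhood in the fiber of each of its points, the morphism $\tau\colon\spec D'\to\A^{1}_{R}$ is \'etale at all closed points. By Nakayama's lemma, it restricts to a closed immersion on $Z'$.

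Now spread $\spec D'$ out to an affine scheme $C\supset Z'$, \'etale over $\PP^{1}_{R}$, such that $Z'$ is the inverse image of $Z$ in $C$ and $\tau\colon C\to\A^{1}_{R}$ is \'etale. Then $Z'$ is open and closed in $\tau^{-1}(\tau(Z'))$. After shrinking $C$, we may assume that these schemes are equal. Note that $\tau(Z')$ is finite over $R$, and therefore closed in $\PP^{1}_{R}$ and disjoint from $\infty$.

The scheme $C\times_{\PP^{1}_{R}}C$, formed by means of $\tau$, is covered by two open subschemes, namely the diagonal and the product of $C\setminus Z'$ with itself. Thus a trivialization of $E$ over $C\setminus Z'$ glues $E_{C}$ and the trivial torsor over $\PP^{1}_{R}\setminus\tau(Z')$ to a $G$-torsor $\mathcal F$ over $\PP^{1}_{R}$ with $\tau^{*}\mathcal F\simeq E_{C}$. Since $\tau\circ s=0$, the restriction of $\mathcal F$ to $0$ is $E$. Its restriction to $\infty$ is trivial. Theorem \ref{P1} completes the proof.
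\end{proof}

\section{Reductive group schemes}

We can now prove the first theorem of the Introduction.

\begin{theorem}\label{main1} Let $R$ be a semilocal domain which is ind-smooth over a Pr\"ufer domain $\OO$, let $K$ be its field of fractions and let $G$ be a reductive $R$-group scheme. Then the map
\[
H^{1}(R_{\et},G)\to H^{1}(K_{\et},G)
\]
is injective.
\end{theorem}
\begin{proof} Twists of $G$ are reductive. Thus, by Subsection \ref{tors}, it suffices to show that a generically trivial $G$-torsor $E$ is trivial.

Since $R$ is normal, we may write $G\simeq G_{0}^{P}$, where $G_{0}$, $H$ and $P$ are as in Lemma \ref{isot}. Apply Proposition \ref{const} to $H_{\OO}$ and $P$. We obtain a semilocal Pr\"ufer domain $\OO'$ over which $R(T)$ is ind-smooth and a reductive $\OO'$-group scheme $G'=G_{0}^{P'}$ such that
\[
G\times_{R}R(T)\simeq G'\times_{\OO'}R(T).
\]
Then $E_{R(T)}$ is a generically trivial $G'$-torsor over the semilocal domain $R(T)$. It is trivial by Theorem \ref{GL}, whence $E$ is trivial by Proposition \ref{desc}.
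\end{proof}

By a {\it modification} of an integral scheme $S$ we mean a proper birational morphism $S'\to S$ with $S'$ integral.

\begin{corollary}\label{modif} Let $S$ be an integral noetherian scheme, $X$ a smooth $S$-scheme of finite type, $G$ a reductive $X$-group scheme and $E$ a $G$-torsor which is trivial at the generic points of $X$. Then there exists a modification $S'\to S$ such that $E$ is Zariski locally trivial over $X\times_{S}S'$.
\end{corollary}
\begin{proof} The modifications of $S$ form a cofiltered system. Let $\mathfrak X$ be the inverse limit of the topological spaces underlying the schemes $X_{S'}$. These spaces are spectral and the transition maps are spectral and surjective. Hence $\mathfrak X$ is quasi-compact and maps onto every $X_{S'}$.

A point of $\mathfrak X$ determines compatible points $x'\in X_{S'}$ and $s'\in S'$. By Zariski's description of the space of valuations, $V=\varinjlim\OO_{S',s'}$ is a valuation ring of the function field of $S$. Further, $\varinjlim\OO_{X_{S'},x'}$ is a local ring of the smooth $V$-scheme $X_{V}$, and its field of fractions is the residue field of a generic point of $X$. By the theorem, $E$ is trivial over this ring. Thus $E$ is trivial over an open neighborhood of $x'$ in $X_{S'}$ for some $S'$.

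The inverse images of finitely many of these neighborhoods cover $\mathfrak X$. Any modification of $S$ which dominates the finitely many modifications involved has the required property.
\end{proof}

The next corollary concerns regular local rings which are ramified as soon as $a>1$. They are not assumed to contain a ramified discrete valuation ring.

\begin{corollary}\label{tame} Let $(R,\m)$ be a regular local ring of residue characteristic $p>0$. Assume that $p=ux^{a}$, where $u$ is a unit, $x\in\m\setminus\m^{2}$ and $a$ is prime to $p$. Then \eqref{res} is injective for every reductive $R$-group scheme $G$.
\end{corollary}
\begin{proof} Let $t$ be a single indeterminate and set $v=ut^{-a}$ and $w=xt$ in $R(t)$, so that $p=vw^{a}$. The ring
\[
\OO=\Z[V]_{(p)}[W]/(VW^{a}-p)
\]
is a discrete valuation ring with uniformizer $W$ and residue field $\F_{p}(V)$. The image of $v$ in $k(\m)(t)$ is transcendental over $\F_{p}$. Hence $V\mapsto v$, $W\mapsto w$ defines a local homomorphism $\OO\to R(t)$, which is flat since $R(t)$ is a domain and $w\neq 0$.

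The generic fiber of this homomorphism is regular and of characteristic $0$. Its closed fiber is the regular local ring $A=(R/x)(t)$. Since
\[
\partial v/\partial t=-aut^{-a-1}
\]
is a unit, $dv$ is nonzero in $\Omega_{A/\F_{p}}\otimes_{A}k(\m)(t)$. Therefore $A$ is geometrically regular over $\F_{p}(V)$ \cite[Tag 07E5]{sp}, and $R(t)$ is ind-smooth over $\OO$.

By the theorem, a generically trivial torsor over $R$ under any reductive $R$-group scheme becomes trivial over $R(t)$. It is then trivial by Proposition \ref{desc}.
\end{proof}

\begin{remarks}\label{rems}\indent
\begin{enumerate}
\item[(a)] If $\OO$ is a Dedekind domain, then so is $\OO'$, and the proof of the theorem deduces the main result of \cite{liu} from the noetherian case of Theorem \ref{GL}. If $R$ is a local ring of a smooth variety over an infinite field, then Theorem \ref{GL} and Proposition \ref{desc} may be replaced by the main result of \cite{rag} and Lemma \ref{spec}(i). This gives a short proof of the Fedorov--Panin theorem for such rings.
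\item[(b)] Let $R$ be any regular local ring of mixed characteristic $(0,p)$ and let $G$ be a reductive $R$-group scheme. Proposition \ref{const} for $\OO=\Z$ shows that $G_{R(T)}$ is defined over a discrete valuation ring $\OO'\subset R(T)$ with uniformizer $p$. By Proposition \ref{desc}, the Grothendieck--Serre conjecture for all regular local rings therefore follows from its special case for constant groups. However, if $p\in\m^{2}$, then $R(T)$ is not ind-smooth over $\OO'$ and Theorem \ref{GL} does not apply.
\end{enumerate}
\end{remarks}

\section{Algebraic groups}

In this section $k$ is a field and $R$ is a noetherian semilocal domain which is geometrically regular over $k$. Thus $R$ is regular and ind-smooth over $k$. We write $K$ for its field of fractions.

\begin{lemma}\label{unip} Assume that $k$ is perfect. Let $H$ be a smooth affine algebraic $k$-group which acts by automorphisms on a smooth connected unipotent $k$-group $U$, and let $P$ be an $H$-torsor over $R$. Then every $U^{P}$-torsor over $R$ is trivial.
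\end{lemma}
\begin{proof} The terms of the derived series of $U$ are smooth, connected and stable under $H$. Hence we may assume that $U$ is commutative.

Embed $H$ in some $\GL_{n,k}$. By Proposition \ref{const}, $U^{P}\times_{R}R(T)$ is the base change of a group $U'=U^{P'}$ over a field $F\subset R(T)$. The groups $U'$ and $U_{F}$ become isomorphic over a separable closure of $F$, and $U$ is split since $k$ is perfect. Therefore $U'$ is split \cite[Theorem B.3.4]{cgp}, i.e., it is a successive extension of copies of $\mathbb G_{a,F}$. It follows that every $U^{P}$-torsor over $R$ becomes trivial over $R(T)$.

By Lemma \ref{spec}(ii), such a torsor is split by finite \'etale extensions of degrees $\ell$ and $\ell+1$ for some $\ell$. By corestriction, its class in the abelian group $H^{1}(R_{\et},U^{P})$ is annihilated by both integers. Thus it is zero.
\end{proof}

\begin{theorem}\label{main2} Let $G$ and $M$ be algebraic $k$-groups, where $M$ acts on $G$ by group automorphisms, and let $P$ be an \'etale $M$-torsor over $R$. Then the map
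\[
H^{1}(R_{\et},G^{P})\to H^{1}(K_{\et},G^{P})
\]
is injective. In particular, $H^{1}(R_{\et},G)\to H^{1}(K_{\et},G)$ is injective.
\end{theorem}
\begin{proof} By Subsection \ref{tors} and \eqref{twtw}, it suffices to show, for all $G$, $M$ and $P$, that a generically trivial $G^{P}$-torsor $E$ is trivial. Fix $\sigma\in E(K)$. We begin with three reductions.

First, $G$ contains a smooth closed subgroup $G^{\natural}$ such that $G^{\natural}(L)=G(L)$ for every separable field extension $L/k$ \cite[Lemma C.4.1]{cgp}. An algebra which is \'etale over $R$ or over $K$ is reduced, and its residue fields at minimal primes are separable over $k$. Hence $G^{\natural}$ and $G$ define the same sheaf on $R_{\et}$ and on $K_{\et}$. The same is true of $M^{\natural}$ and $M$. Further, $M^{\natural}$ preserves $G^{\natural}$, since $M^{\natural}\times_{k}G^{\natural}$ is smooth. Thus we may assume that $G$ and $M$ are smooth.

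Next, the identity component $G^{0}$ is stable under $M$ and $E/(G^{0})^{P}$ is finite and \'etale over $R$. Since $R$ is normal, the image of $\sigma$ extends to a section of this quotient. The inverse image of that section in $E$ is a $(G^{0})^{P}$-torsor which contains $\sigma$, and it suffices to show that it is trivial. Thus we may assume that $G$ is connected.

Finally, the quotient $H$ of $M$ by the kernel of the action is smooth. It acts faithfully on the irreducible scheme $G$ and fixes the origin, whence it is affine \cite[Proposition 3.1.6]{br}. Replacing $P$ by $P\wedge^{M}H$, we may assume that $M=H$ is a smooth closed subgroup of some $\GL_{n,k}$.

We now apply Proposition \ref{const} with $\OO=k$. It yields a field $F$ over which $R(T)$ is ind-smooth and a smooth algebraic $F$-group $G'=G^{P'}$ such that
\[
G^{P}\times_{R}R(T)\simeq G'\times_{F}R(T).
\]
By Theorem \ref{BCS}, the generically trivial $G'$-torsor $E_{R(T)}$ is trivial. If $k$ is infinite, then Lemma \ref{spec}(i) shows that $E$ is trivial, and the proof is complete.

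It remains to treat the case where $k$ is finite, and therefore perfect. By Chevalley's theorem, $G$ has a largest smooth connected affine subgroup $L$, which is normal, and $A=G/L$ is an abelian variety. Let $U$ be the unipotent radical of $L$, so that $L/U$ is reductive. Both $L$ and $U$ are stable under the smooth group $H$.

The quotient $E/L^{P}$ is \'etale locally on $R$ isomorphic to $A_{R}$. A rational map from a regular scheme to an abelian variety is defined everywhere \cite[\S8.4, Corollary 6]{blr}. Hence the image of $\sigma$ extends to a section of $E/L^{P}$ \'etale locally on $R$, and then over $R$ by uniqueness. As above, we may therefore assume that $G=L$.

Now $E/U^{P}$ is a generically trivial torsor under the reductive $R$-group scheme $(L/U)^{P}$. It has a section by Theorem \ref{main1}. The inverse image of this section in $E$ is a $U^{P}$-torsor, which has an $R$-point by Lemma \ref{unip}. Thus $E$ is trivial.
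\end{proof}

\begin{corollary} Let $G$ be an algebraic $k$-group and let $Y=G/L$, where $L$ is a smooth closed subgroup of $G$. If two points of $Y(R)$ lie in the same $G(K)$-orbit, then they lie in the same $G(R)$-orbit.
\end{corollary}
\begin{proof} Over either $R$ or $K$, two points of $Y$ lie in the same orbit if, and only if, the fibers of $G\to Y$ over them are isomorphic $L$-torsors. Now apply the theorem to $L$.
\end{proof}

\begin{corollary} Let $V$ be either a finite-dimensional $k$-algebra, not necessarily associative, or a projective $k$-scheme equipped with an ample invertible sheaf. Let $V_{1}$ and $V_{2}$ be objects of the same kind over $R$ which are \'etale locally isomorphic to $V_{R}$. If $V_{1}$ and $V_{2}$ are isomorphic over $K$, then they are isomorphic over $R$.
\end{corollary}
\begin{proof} The automorphism functor of $V$ is represented by an algebraic $k$-group $G$, which need not be smooth or reductive. The sheaves $\mathrm{Isom}(V_{R},V_{i})$ are \'etale $G$-torsors over $R$ which become isomorphic over $K$. They are isomorphic by the theorem, whence $V_{1}\simeq V_{2}$ by descent.
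\end{proof}

\begin{remark} If $G$ is not smooth, Theorem \ref{main2} concerns only those torsors that are locally trivial for the \'etale topology. We make no assertion about the remaining fppf torsors.
\end{remark}

\end{document}
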